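# Every squared graph norm is the index of an irreducible hyperfinite subfactor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real number $\ge 2+\sqrt5$ is the index of an irreducible subfactor of the hyperfinite II$_1$ factor $R$. More generally, every squared norm of a bipartite graph is such an index. Above 4, the subfactor can be chosen with Temperley–Lieb–Jones standard invariant. It follows that $SU_\nu(2)$ acts minimally on the injective III$_1$ factor whenever $0<|\nu|\le 0.786$.

## 1. Introduction

Doplicher, Pinzari and Zuccante [DPZ] studied tensor powers of bimodules as a step towards describing superselection sectors of low-dimensional field theories by quantum symmetries. Local observable algebras are typically injective factors. A basic question is therefore which dimensions an irreducible bimodule over an injective factor can have.

For $R$ this is Problem 1 of Jones [J]: determine the set $\mathcal C(R)$ of finite indices of irreducible subfactors of $R$.

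Let $\mathbb E^2$ be the set of finite squared norms of bipartite graphs, finite or infinite. It contains $[2+\sqrt5,\infty)$ and is countable below $2+\sqrt5$ [H, Sh].

**Previous results.**

- Jones [J] determined $\mathcal C(R)\cap[1,4]$, which equals $\mathbb E^2\cap[1,4]$.
- Popa [P1] realized every index above 4 by irreducible subfactors that are not hyperfinite. He conjectures that $\mathcal C(R)\subset\mathbb E^2$ [P2].
- Hyperfinite examples above 4 include the finite depth subfactors, those of Haagerup, Ocneanu and Schou [Sc], and those with rational index due to Bisch [B] and Stojanovic [St]. To my knowledge, only countably many elements of $\mathcal C(R)$ were known.
- Bisch and Cáceres [BC] obtained the Temperley–Lieb–Jones (TLJ) standard invariant in $R$ at the indices of irreducible finite depth subfactors in $(4,3+\sqrt5]$. Kitamura [K] obtained it at all integers $\ge4$.
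- Ueda [U] asked which non-Kac compact quantum groups act minimally on injective factors. Kitamura [K] showed that $SU_\nu(2)$ does when $\nu+\nu^{-1}$ is a negative integer or an even integer.

**New results.**

**Theorem A.** *Let $\delta>2$ and $\delta^2\in\mathbb E^2$. Then $R$ has an irreducible subfactor of index $\delta^2$ with TLJ standard invariant, that is, with principal graph $A_\infty$. Consequently*
$$[2+\sqrt5,\infty)\subset\mathbb E^2\subset\mathcal C(R).$$

**Theorem B.** *Let $0<|\nu|<1$ and $(\nu+\nu^{-1})^2\in\mathbb E^2$. This holds whenever $\nu^2\le(\sqrt5-1)/2$. Then $\operatorname{Rep}SU_\nu(2)$ has a fully faithful unitary tensor functor into the bimodules over $R$, and $SU_\nu(2)$ acts minimally on the injective III$_1$ factor.*

Theorem A settles Jones's problem outside the interval $(4,\,4.236\ldots)$. Inside that interval it realizes every value allowed by Popa's conjecture. I do not prove that conjecture, which is now equivalent to $\mathcal C(R)=\mathbb E^2$.

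**Method.** The usual construction needs a finite-dimensional bi-unitary connection: a matrix that is unitary in two different arrangements of its entries. We show that approximate connections suffice (§5). To find them, we minimize the failure of bi-unitarity among Connes embeddable unitaries whose moments are given by Temperley–Lieb diagrams. A second variation, in a direction built from free Gaussian noise, shows that the minimum is zero (§4).

Throughout, $\delta^2\in\mathbb E^2$ and $\delta=q+q^{-1}$ with $q>1$.

## 2. A graph with a summable eigenvector

**Lemma 1.** *There is a connected bipartite graph whose adjacency matrix has a positive summable eigenvector $\mu$ with eigenvalue $\delta$.*

*Proof.* If $\delta$ is the norm of a finite bipartite graph, use Perron–Frobenius. Otherwise $\delta$ is a limit point of such norms.

Suppose first that $\delta^2<2+\sqrt5$. Hoffman's classification of limit points [H] says that $q^{2n+2}=1+q^2+\dots+q^{2n-2}$ for some $n\ge2$. Take the tree with three arms of lengths $1,n,\infty$. Put $[j]=(q^j-q^{-j})/(q-q^{-1})$. Give the centre weight 1, and give the $j$-th vertices of the arms the weights $\delta^{-1}$, $[n+1-j]/[n+1]$ and $q^{-j}$ respectively. The eigenvalue equation at the centre is Hoffman's equation. For $\delta^2=2+\sqrt5$, take $n=\infty$.

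Now suppose that $\delta^2>2+\sqrt5$, that is, $q^4>q^2+1$. We use a greedy caterpillar, following Shearer [Sh]. Put $m=q^{-1}+\delta^{-1}$. Then $m<q$ and
$$2-m(\delta-\delta^{-1})=\frac{q^4-q^2-1}{q^2(q^2+1)^2}>0 .$$
Start with $x_0=\delta$. Let $n_k$ be the largest integer such that $r_k:=x_k-n_k/\delta\ge q^{-1}$, and put $x_{k+1}=\delta-1/r_k$. Inductively,
$$n_k\ge0,\qquad q^{-1}\le r_k<m,\qquad q^{-1}\le x_{k+1}<\delta-1/m<q .$$
Attach $n_k$ leaves to the vertex $k$ of a ray. Put $\mu_0=1$ and $\mu_{k+1}=r_k\mu_k$, and give each leaf at $k$ the weight $\mu_k/\delta$. This is a $\delta$-eigenvector. The leaves at $k$ have total weight at most $\delta\mu_k$, so it remains to show that $\sum\mu_k<\infty$.

Let $f(x)=(x-q^{-1})(q-x)$ and $\chi_k=\mu_k^2f(r_k)$. Then $\chi_{k-1}=\mu_k^2f(x_k)$ for $k\ge1$. So $\chi_k=\chi_{k-1}$ if $n_k=0$. If $n_k\ge1$, then $x_k$ lies in the compact subset $[m,\delta-1/m]$ of $(q^{-1},q)$, and
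$$f(x_k)-f(r_k)=(x_k-r_k)(\delta-x_k-r_k)\ge\delta^{-1}(2/m-\delta+\delta^{-1})>0 .$$
Thus $\chi$ drops by a fixed factor at each vertex with leaves, and $\mu$ decays geometrically along these vertices.

If $a<b$ are consecutive vertices with leaves, summing the eigenvalue equation gives $(\delta-2)\sum_{a<k<b}\mu_k\le\mu_a+\mu_b$. If there is a last such vertex, then $r_k=q^{-1}$ from there on, since otherwise $r_k\to q>m$. In both cases $\mu$ is summable. ∎

Fix such a graph, and normalize $\mu$ by $\sum_v\mu(v)^2=1$.

## 3. Arrays

We use the path model of the Temperley–Lieb category, as in Ocneanu's connections and Jones's graph planar algebra, with operator coefficients.

### Paths and diagrams

Each edge is taken with both orientations. A path $\alpha$ has a source $s\alpha$, a target $t\alpha$, a reverse $\bar\alpha$ and a weight $w(\alpha)=\mu(t\alpha)/\mu(s\alpha)$. Paths of length 0 are vertices. For edges we have $\sum_{se=v}w(e)=\delta$. Hence $\delta^{-1}\le w(e)\le\delta$, and the degrees are bounded.

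Let $TL(m,n)$ be the span of the Temperley–Lieb diagrams with $m$ outputs and $n$ inputs, with loop value $\delta$. Write $1_k$ for the identity on $k$ strands, $1=1_1$, and $\cap=\cup^*$, where $\cup\in TL(2,0)$. Diagrams act as matrices indexed by pairs of paths with the same endpoints. Tensor product is concatenation, and the nonzero entries of $\cup$ are $\cup_{e\bar e,\,se}=w(e)^{1/2}$.

### Coefficients

A *coefficient algebra* is a von Neumann algebra $P$ with a faithful normal finite trace $\tau$ and a partition of unity into projections $p_{v,v'}$ with
$$\tau(p_{v,v'})=\mu(v)\mu(v').$$
Let $D$ be the von Neumann algebra generated by these projections. Call $P$ *embeddable* if it embeds in $R^\omega$, preserving normalized traces.

Let $\mathcal M(m,n)$ be the space of uniformly bounded arrays
$$z_{\alpha\gamma}\in p_{s\alpha,s\gamma}\,P\,p_{t\alpha,t\gamma},\qquad|\alpha|=m,\quad|\gamma|=n .$$
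Diagrams act on both sides by matrix multiplication. Define
$$(z\boxtimes z')_{\alpha\alpha',\gamma\gamma'}=z_{\alpha\gamma}z'_{\alpha'\gamma'},\qquad \bar z_{\alpha\gamma}=\big(w(\gamma)/w(\alpha)\big)^{1/2}(z_{\bar\alpha\bar\gamma})^* .$$
For diagrams $a,b,a',b'$ we have
$$(azb)\boxtimes(a'z'b')=(a\otimes a')(z\boxtimes z')(b\otimes b').$$
Conjugation reverses $\boxtimes$ and replaces each diagram $b$ by its left-right mirror image $b^\vee$. The space $B=\mathcal M(0,0)$ is the algebra $D'\cap P$. We write $\mathbf 1$ for its unit. It acts on arrays on both sides by $\boxtimes$.

For $x,y\in\mathcal M(1,1)$, the matrix product $y^*x$ lies in the von Neumann algebra $\mathcal A$ of bounded matrices $(a_{ff'})$ such that $a_{ff'}\in\bigoplus_vp_{v,tf}Pp_{v,tf'}$ and $a_{ff'}=0$ unless $sf=sf'$. The algebra $B$ embeds diagonally in $\mathcal A$. The formulas
$$E(a)=\delta^{-1}\sum_fw(f)^{-1}a_{ff},\qquad \operatorname{tr}(a)=\sum_{v,v'}\mu(v)\mu(v')\,\tau(p_{v,v'}E(a))$$
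define a conditional expectation $E:\mathcal A\to B$ and a faithful normal tracial state on $\mathcal A$. Put
$$\langle x,y\rangle=\operatorname{tr}(y^*x)=\delta^{-1}\sum_{e,f}\mu(te)\mu(sf)\,\tau(y_{ef}^*x_{ef}).$$
The following identities are immediate on entries:
$$xy^*z=(1\otimes\cap)(x\boxtimes\bar y\boxtimes z)(\cup\otimes1),\qquad\langle\bar x,\bar y\rangle=\langle y,x\rangle,\tag{1}$$
$$E(y^*x)=\delta^{-1}\cap(\bar y\boxtimes x)\cup,\qquad y^*x=b\in B\iff\cap(\bar y\boxtimes x)=b\,\cap .\tag{2}$$

Call $u\in\mathcal M(1,1)$ *unitary* if $u^*u=1$. Each finite block $(u_{ef})_{te=v,\,sf=v'}$ is then a partial isometry from $\operatorname{diag}(p_{v,tf})$ onto $\operatorname{diag}(p_{se,v'})$, because both projections have trace $\delta\mu(v)\mu(v')$. Consequently
$$(u\boxtimes\bar u)\cup=\cup\mathbf 1,\qquad E(\bar u^*\bar u)=1 .\tag{3}$$
The conjugate $\bar u$ need not be unitary. A unitary with $\bar u=u$ is a bi-unitary connection with coefficients in $P$.

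### Planar families

Conditional expectations onto subalgebras of the coefficient algebra are applied entrywise. An array $z\in\mathcal M(m,n)$ has *planar mean* if
$$E_D(z)\in\operatorname{span}\{a\mathbf 1b^*:\ a\in TL(m,0),\ b\in TL(n,0)\}.$$
A set $S\subset\mathcal M(1,1)$ is *planar* if every $\boxtimes$-word in $S\cup\bar S$ has planar mean.

Let $[S]$ consist of the arrays that are entrywise $\|\cdot\|_2$-limits of linear combinations of arrays $azb$, where $z$ is such a word (possibly empty) and $a,b$ are diagrams. It is closed under $\boxtimes$, conjugation and multiplication by diagrams. By (1), it is also closed under $(x,y,z)\mapsto xy^*z$.

The span above is finite-dimensional. So if $S$ is planar, every element of $[S]$ has planar mean, and every subset of $[S]\cap\mathcal M(1,1)$ is planar.

### Free noise

The following is a two-graph version of the Gaussian model of Guionnet, Jones and Shlyakhtenko [GJS]. Let $\tilde P=P*L(\mathbb F_\infty)$, with the trace extending $\tau$. It is embeddable if $P$ is [Vo].

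In $L(\mathbb F_\infty)$ choose circular elements $c_{ef}$ that are $*$-free apart from the relations $c_{\bar e\bar f}=c_{ef}^*$. Scale them so that $E_P(c_{ef}\,a\,c_{ef}^*)=\tau(a)1$ for $a\in P$. Put
$$\xi_{ef}=\big(\delta\mu(te)\mu(sf)\big)^{-1/2}\,p_{se,sf}\,c_{ef}\,p_{te,tf}.$$
Then $\bar\xi=\xi$. Write $\hat a=(1\otimes a\otimes1)\cup$ for $a\in TL(m,0)$. For an array $z$ over $P$, comparing entries gives
$$E_D(z)=\sum_ja_j\mathbf 1b_j^*\quad\Longrightarrow\quad E_P(\xi\boxtimes z\boxtimes\xi)=\delta^{-1}\sum_j\hat a_j\mathbf 1\hat b_j^* .\tag{4}$$

**Lemma 2.** *If $S$ is planar over $P$, then $S\cup\{\xi\}$ is planar over $\tilde P$. There is a planar unitary over an embeddable coefficient algebra.*

*Proof.* By the free Wick formula, the expectation onto $P$ of a word is a sum over non-crossing pairings of its letters $\xi$. Each term is evaluated by repeatedly replacing an innermost $\xi\boxtimes z\boxtimes\xi$ by its expectation. By (4), each term lies in $[S]$. This proves the first claim.

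Now take $P=D$ and $S=\emptyset$. Both $E_D(\xi^*\xi)$ and $E_D(\xi\xi^*)$ are identity matrices, so the Wick formula shows that the moments of $\xi^*\xi$ are the Catalan numbers. Its law is therefore the free Poisson law of parameter one, which has no atom at 0. Hence $\lim_{\varepsilon\to0}\xi(\varepsilon+\xi^*\xi)^{-1/2}$ is a unitary in $[\xi]$. ∎

## 4. An embeddable bi-unitary connection

**Theorem 3.** *There is a planar unitary $u$ over an embeddable coefficient algebra such that $\bar u=u$.*

Minimize $\|u-\bar u\|_2$ over all planar unitaries over embeddable coefficient algebras. This class is nonempty by Lemma 2.

The minimum is attained. Take the entrywise ultraproduct of a minimizing sequence, and the von Neumann algebra generated by its entries and $D$. Unitarity and embeddability pass to the limit. Planarity passes to the limit because the spans in its definition are finite-dimensional. The norms converge because $\mu$ is summable.

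Fix a minimizer $u$ over $P$, adjoin $\xi$ as above, and put
$$d=u-\bar u,\qquad r=u^*d,\qquad g=E(r).$$
We must prove that $d=0$.

Let $\mathcal H$ be the Hilbert space completion of $\mathcal M(1,1)$ over $\tilde P$. It carries two antiunitary involutions, $\sigma z=\bar z$ and $Jz=uz^*u$. The orthogonal projection $\Pi z=uE(u^*z)$ commutes with $J$. Define
$$V=-J\sigma,\qquad T=\big(1-(1+q^{-2})\Pi\big)V .$$
Then $V$ is unitary, $T$ is a contraction, and
$$T^*=\sigma T\sigma,\qquad TT^*=1-(1-q^{-4})\Pi,\qquad \Pi T=-q^{-2}\Pi V=\frac{T-V}{q\delta}.\tag{5}$$

### 4.1 The second variation

**Lemma 4.** *We have $r=r^*$ and $g=\frac12E(d^*d)\ge0$. There is a constant $C$ with the following property. Let $\eta=\bar\eta$ lie in the closure of $[u,\xi]\cap\mathcal M(1,1)$ in $\mathcal H$, and let $y=\Pi(1-V)\eta$. Then*
$$\langle\eta r,\eta\rangle\le\langle yg,y\rangle+C\|\eta\|_2\,\|(1-\Pi)(1-V)\eta\|_2 .\tag{6}$$

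*Proof.* Let $A=A^*\in\mathcal A$, over $\tilde P$, satisfy $uA\in[u,\xi]$. Put $h=iuA$. For real $\theta$, the unitary $ue^{i\theta A}$ lies in $[u,\xi]$, so it competes in the minimization.

Since $\bar d=-d$, the first derivative of the squared norm at $\theta=0$ is $4\operatorname{Re}\langle h,d\rangle=4\operatorname{tr}(A\operatorname{Im}r)$. Taking $A=\operatorname{Im}r$ gives $r=r^*$. Then (3) gives $E(d^*d)=2g$. The coefficient of $\theta^2$ is nonnegative, which says that
$$2\operatorname{tr}(rA^2)\le\|h-\bar h\|_2^2 .\tag{7}$$

By continuity it suffices to prove (6) for $\eta\in[u,\xi]$. Write
$$u^*\eta=\kappa+\kappa'+iA,$$
where $\kappa,\kappa',A$ are self-adjoint, $\kappa\in B$ and $E(\kappa')=0$. Then $uA=(\eta-J\eta)/2i\in[u,\xi]$. Also $y=2u\kappa$ and $(1-\Pi)(1-V)\eta=2u\kappa'$. Below, $\approx$ and $\lesssim$ allow an error $O(\|\eta\|_2\|\kappa'\|_2)$.

Put $m=\kappa\bar u-u\kappa$ and $m'=\bar u\kappa-\kappa u$. Since $\bar\eta=\eta$, we have $\|h-\bar h-m\|_2\le2\|\kappa'\|_2$. Expanding $\eta^*\eta$ and using $r=d^*u$ gives
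$$\langle\eta r,\eta\rangle\approx\operatorname{tr}(rA^2)+\operatorname{tr}(g\kappa^2)-2\operatorname{Re}\langle h\kappa,d\rangle .$$
The numbers $\langle h\kappa,u\rangle=i\operatorname{tr}(A\kappa)$ and $\langle h,\kappa u\rangle=i\operatorname{tr}(u^*\kappa uA)$ are purely imaginary. Using (1) and $\bar m=-m$, we get
$$-2\operatorname{Re}\langle h\kappa,d\rangle=2\operatorname{Re}\langle h\kappa,\bar u\rangle=2\operatorname{Re}\langle\bar h-h,\kappa u\rangle\approx-2\operatorname{Re}\langle m,\kappa u\rangle=\operatorname{Re}\langle m,m'\rangle .$$
Together with (7), this yields
$$2\langle\eta r,\eta\rangle\lesssim2\operatorname{tr}(g\kappa^2)+\|m+m'\|_2^2-\|m'\|_2^2 .\tag{8}$$

By (3), both $\|m\|_2^2$ and $\|m'\|_2^2$ equal $2\|\kappa\|_2^2-2\operatorname{Re}\langle\kappa\bar u\kappa,u\rangle$. Hence $\|m'\|_2\ge\frac12\|m+m'\|_2$. Moreover $m+m'=-\kappa d-d\kappa$, and $\|\kappa d\|_2^2=\|d\kappa\|_2^2=2\operatorname{tr}(g\kappa^2)$. The right side of (8) is therefore at most
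$$2\operatorname{tr}(g\kappa^2)+\tfrac34\cdot8\operatorname{tr}(g\kappa^2)=8\operatorname{tr}(g\kappa^2)=2\langle yg,y\rangle .\qquad∎$$

### 4.2 Two trace identities

Consider the operators on $\mathcal H$ of the form
$$(Xz)_{ef}=\sum a\,z_{e'f'}\,b,\qquad a\in p_{se,sf}Pp_{se',sf'},\quad b\in p_{te',tf'}Pp_{te,tf}.$$
We require uniform bounds on the number of terms, on their norms, and on the distance from $(e,f)$ to $(e',f')$. These operators form a $*$-algebra. It contains $V$, $\Pi$, and the right multiplications $R_a$ by elements $a\in\mathcal A$ over $P$.

By the normalization of $\xi$,
$$\operatorname{Tr}(X):=\langle X\xi,\xi\rangle=\delta^{-2}\sum_{e,f}\ \sum_{\text{terms with }(e',f')=(e,f)}\tau(a)\tau(b).$$
This is an absolutely convergent matrix trace over $P\otimes P^{\rm op}$. So $\operatorname{Tr}$ is a tracial state on the norm closure of the algebra. Put $\varphi(X)=\operatorname{Tr}(R_gX)$, a positive functional.

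**Lemma 5.** *For all $k\ge0$ and all $\beta\in B$ over $P$,*
$$\operatorname{Tr}(R_rT^k)=\varphi(T^k),\qquad\operatorname{Tr}(R_\beta\Pi T^k)=\delta^{-2}\operatorname{Tr}(R_\beta T^k).\tag{9}$$

The constant in the definition of $T$ was chosen so that $T$ contains a Kauffman crossing. The lemma expresses that a strand can be pulled over a Temperley–Lieb diagram. The proof is algebraic.

*Proof.* By (1), (2) and $1+q^{-2}=\delta/q$,
$$Vz=-(1\otimes\cap)(u\boxtimes z\boxtimes u)(\cup\otimes1),\qquad Tz=-(1\otimes\cap)(u\boxtimes z\boxtimes u)K_1,$$
where $K_1=\cup\otimes1-q^{-1}\,1\otimes\cup$. Put $K_0=1$, and for $k\ge1$ put
$$K_k=(1\otimes K_{k-1}\otimes1)K_1,\qquad K_k'=(1\otimes K_{k-1}\otimes1)(\cup\otimes1).$$
With $U=u^{\boxtimes k}$, there is a diagram $L_k\in TL(1,2k+1)$ such that
$$T^k\xi=(-1)^kL_k(U\boxtimes\xi\boxtimes U)K_k,\qquad VT^{k-1}\xi=(-1)^kL_k(U\boxtimes\xi\boxtimes U)K_k'.\tag{10}$$

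*Step 1: removing caps.* Direct expansion gives
$$(\cap\otimes1_3)K_2=(1-\delta q^{-1}+q^{-2})\,\cup\otimes1-q^{-1}\,1\otimes\cup=-q^{-1}\,1\otimes\cup,$$
$$(\cap\otimes1_3)K_2'=(1-\delta q^{-1})\,\cup\otimes1=-q^{-2}\,\cup\otimes1 .$$
Since $K_{i+j}=(1_i\otimes K_j\otimes1_i)K_i$, the first formula implies
$$(1_i\otimes\cap\otimes1_{2k-1-i})K_k=-q^{-1}(1_{2k-3-i}\otimes\cup\otimes1_i)K_{k-2}\qquad(0\le i\le k-2).$$
The same identity holds with $K'$ in place of $K$ when $i\ge1$.

Let $b\in TL(k,0)$ be a diagram, with $k\ge2$ even. If $k\ge4$, then $b$ joins two adjacent points, neither of which is the first point. Removing such arcs one at a time reduces to the case $k=2$, and gives
$$(\hat b^*\otimes1_k)(1\otimes K_k)=(-q)^{-k/2}\,b^\vee\cap,\qquad(\hat b^*\otimes1_k)(1\otimes K_k')\cup=q^{-1}(-q)^{-k/2}\,b^\vee .\tag{11}$$

*Step 2: the case $k\ge1$.* By planarity, $E_D(U)=\sum_ba_b\mathbf 1b^*$, where $b$ runs over the diagrams in $TL(k,0)$. The sum is empty if $k$ is odd. Let $z$ be either array in (10), and let $K$ be $K_k$ or $K'_k$ accordingly. By (4),
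$$E_P\big(\cap(\xi\boxtimes z)\big)=\sum_bY_b\,(\hat b^*\otimes1_k)(1\otimes K),$$
where $Y_b=(-1)^k\delta^{-1}\cap(1\otimes L_k)(\hat a_b\otimes1_k)U$ does not depend on $K$.

Put $\beta_k=\sum_b(-q)^{-k/2}Y_bb^\vee\in B$. By (2) and (11),
$$E_P(\xi^*T^k\xi)=\beta_k,\qquad E\big(E_P(\xi^*VT^{k-1}\xi)\big)=(q\delta)^{-1}\beta_k .$$
Since $\beta_k\in B$, we obtain $\operatorname{Tr}(R_rT^k)=\operatorname{tr}(r\beta_k)=\operatorname{tr}(g\beta_k)=\varphi(T^k)$. By (5) and $q\delta-1=q^2$,
$$\operatorname{Tr}(R_\beta\Pi T^k)=\frac1{q\delta}\Big(1-\frac1{q\delta}\Big)\operatorname{tr}(\beta\beta_k)=\delta^{-2}\operatorname{Tr}(R_\beta T^k).$$

*Step 3: the case $k=0$.* We have $E_P(\xi^*\xi)=1$, which gives the first identity. Planarity and (3) give $E_D(u\boxtimes\bar u)=\delta^{-1}\cup\mathbf 1\cap$. Hence, by (2) and (4),
$$E_P\big(E(\xi^*u)E(u^*\xi)\big)=\delta^{-2}(\cap\otimes\cap)\,E_P(\xi\boxtimes u\boxtimes\bar u\boxtimes\xi)\,(\cup\otimes\cup)=\delta^{-2}\mathbf 1 .$$
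This gives the second identity. ∎

### 4.3 Proof of Theorem 3

For $0<\rho<1$, consider the Poisson kernel of $T$:
$$C_\rho=(1-\rho T)^{-1}+(1-\rho T^*)^{-1}-1=(1-\rho T)^{-1}(1-\rho^2TT^*)(1-\rho T^*)^{-1}\ge0 .$$
By (5) it commutes with $\sigma$. Both $T$ and $T^*$ preserve $[u,\xi]\cap\mathcal M(1,1)$. So Lemma 4 applies to $\eta=C_\rho^{1/2}\xi$.

Sum the identities (9) and their complex conjugates. Since $\operatorname{Tr}$ is a trace and $R_g$ commutes with $\Pi$, we obtain
$$\langle\eta r,\eta\rangle=\varphi(C_\rho),\qquad\varphi(\Pi C_\rho\Pi)=\delta^{-2}\varphi(C_\rho),\qquad\operatorname{Tr}(\Pi C_\rho)=\delta^{-2}\operatorname{Tr}(C_\rho).\tag{12}$$
We now let $\rho\to1$ in (6).

*The error term tends to zero.* By the mean ergodic theorem, $(1-\rho)C_\rho\to2Q$ strongly, where $Q$ projects onto the fixed vectors of $T$. If $Tz=z$, then $\|Tz\|_2=\|Vz\|_2$. This forces $\Pi Vz=0$, and so $\Pi z=\Pi Tz=0$. Thus $\Pi Q=0$, and (12) gives
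$$(1-\rho)\|\eta\|_2^2=\delta^2(1-\rho)\operatorname{Tr}(\Pi C_\rho)\longrightarrow0 .\tag{13}$$
Next, $(1-\Pi)V=(1-\Pi)T$, and by (5),
$$\|(1-\Pi)(1-\rho T)\eta\|_2^2=\operatorname{Tr}\big((1-\Pi)(1-\rho^2TT^*)\big)\le1-\rho^2 .$$
With (13), this gives $\|(1-\Pi)(1-V)\eta\|_2=O(\sqrt{1-\rho})$. By (13) again, the last term of (6) tends to 0.

*The main term.* By (5), $y=\Pi(1+q^2T)\eta$. Put
$$Z=1+\rho q^2T=(1+q^2)-q^2(1-\rho T).$$
Then (13) gives $\langle yg,y\rangle=\varphi(\Pi ZC_\rho Z^*\Pi)+o(1)$.

Let $\lambda=1-\rho^2q^{-4}$, so that $\Pi(1-\rho^2TT^*)=\lambda\Pi$. Using both formulas for $C_\rho$,
$$\begin{aligned}\Pi ZC_\rho Z^*\Pi&=(1+q^2)^2\,\Pi C_\rho\Pi-q^2(1+q^2)\lambda\,\Pi(C_\rho+1)\Pi+q^4\lambda\,\Pi\\&=(1+q^2)(1+\rho^2q^{-2})\,\Pi C_\rho\Pi-q^2\lambda\,\Pi\\&\le\delta^2\,\Pi C_\rho\Pi-(q^2-q^{-2})\,\Pi .\end{aligned}$$
By (9), $\varphi(\Pi)=\delta^{-2}\operatorname{tr}(g)$. So (6) and (12) give
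$$\varphi(C_\rho)\le\varphi(C_\rho)-\frac{q^2-q^{-2}}{\delta^2}\operatorname{tr}(g)+o(1).$$
Since $q>1$, it follows that $\|d\|_2^2=2\operatorname{tr}(g)=0$. ∎

## 5. Proof of Theorem A

We form an infinite product of connections. For exact connections this is the usual commuting square construction; compare also [Va, K]. Ours are only approximate, so the Jones projections arise as limits.

### 5.1 Approximate connections over $R$

Let $\mathcal P_k$ be the algebra of bounded scalar matrices $(a_{\alpha\beta})$, $|\alpha|=|\beta|=k$, supported on pairs of paths with the same endpoints. It contains $TL(k,k)$ and has the finite trace $\sum_\alpha\mu(s\alpha)\mu(t\alpha)a_{\alpha\alpha}$.

For a unitary $u$, put $U_k=u^{\boxtimes k}$. Define a unital completely positive map on $\mathcal P_k$ by
$$\Theta_u(a)_{\gamma\gamma'}=\mu(t\gamma)^{-1}\sum_{\alpha,\beta}\mu(t\alpha)\,a_{\alpha\beta}\,\tau\big(((U_k)_{\alpha\gamma})^*(U_k)_{\beta\gamma'}\big).$$

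**Lemma 6.** *There are unitaries $u_0,u_1,\dots$ over the coefficient algebra $R$ such that $\|u_n-\bar u_n\|_2\le2^{-n}$ and*
$$\operatorname{dist}_2\big(\Theta_{u_n}(a),TL(k,k)\big)\le2^{-n}\|a\|\qquad(a\in\mathcal P_k,\ k\le n).$$

*Proof.* Take $u$ from Theorem 3. Since $\bar U_k\boxtimes U_k$ has planar mean, $\Theta_u(a)$ is a linear combination of the matrices with entries $w(\gamma)^{1/2}b_{\bar\gamma\gamma',\,t\gamma}$, where $b\in TL(2k,0)$ is a diagram. Each of these is the diagram in $TL(k,k)$ obtained by bending $k$ legs of $b$. So $\Theta_u(\mathcal P_k)\subset TL(k,k)$.

Embed $P$ in $R^\omega$, rescaling the trace. After a unitary conjugation we may assume that all $p_{v,v'}$ lie in $R$. Each block of $u$ is a partial isometry between two projections of equal trace in a matrix algebra over $R$. It therefore lifts to a sequence of partial isometries between the same two projections. This gives unitaries $u^{(j)}$ over $R$ that represent $u$ entrywise.

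The sums defining $\|u-\bar u\|_2^2$ and the entries of $\Theta_u(a)$ have summable majorants, uniformly over unitaries $u$ and $\|a\|\le1$. Hence, along $\omega$, we have $\|u^{(j)}-\bar u^{(j)}\|_2\to0$, and each entry of $\Theta_{u^{(j)}}(a)$ converges to that of $\Theta_u(a)$ uniformly for $\|a\|\le1$. These maps are contractions and the trace is finite, so the convergence is also uniform in $\|\cdot\|_2$. Choose the $u_n$ among the $u^{(j)}$. ∎

### 5.2 The inductive limit

Let $R_0$ be a hyperfinite II$_1$ factor, with a rescaled trace and orthogonal projections $\pi^0_v$ of trace $\mu(v)$. Put
$$R_{n+1}=R_n\bar\otimes R,\qquad\pi^{n+1}_{v'}=\sum_v\pi^n_v\otimes p_{v,v'} .$$
For the product trace $\tau$ we have $\tau(\pi_v^n)=\mu(v)$, because $\sum\mu(v)^2=1$.

Let $M_n(k,l)$ consist of the bounded matrices $(x_{\alpha\beta})$, $|\alpha|=k$, $|\beta|=l$, such that $x_{\alpha\beta}\in\pi^n_{t\alpha}R_n\pi^n_{t\beta}$ and $x_{\alpha\beta}=0$ unless $s\alpha=s\beta$. These spaces form a W\*-category with trace
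$$\mathrm t(x)=\sum_\alpha\mu(s\alpha)\tau(x_{\alpha\alpha}),\qquad\mathrm t(1_k)=\delta^k .$$
The algebra $M_n^k=M_n(k,k)$ is a direct sum of hyperfinite II$_1$ factors, one of total trace $\delta^k\mu(v)^2$ for each source $v$.

Adding an edge on the left defines a $*$-functor $\Phi(x)=1\otimes x$, which multiplies $\mathrm t$ by $\delta$. Scalar path matrices are placed in $M_n(k,l)$ by multiplying their entries by $\pi^n_{t\alpha}$. With this identification,
$$\Phi^k(M_n^0)'\cap M_n^k=\mathcal P_k .\tag{14}$$

The elements $c_k=\cup\otimes1_k\in M_n(k+2,k)$ satisfy
$$c_k^*c_k=\delta,\qquad c_{k+1}^*\Phi(c_k)=1,\qquad\Phi^2(x)c_l=c_kx,\qquad\mathrm t\big(c_k^*\Phi(y)c_k\big)=\mathrm t(y)\tag{15}$$
for $x\in M_n(k,l)$ and $y\in M_n^{k+1}$. We write $c_{k,n}$ when the level matters.

With $U_k=u_n^{\boxtimes k}$, define $\iota_n:M_n(k,l)\to M_{n+1}(k,l)$ by
$$\iota_n(x)_{\gamma\gamma'}=\sum_{\alpha,\beta}x_{\alpha\beta}\otimes((U_k)_{\alpha\gamma})^*(U_l)_{\beta\gamma'} .$$
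Since $u_n$ is unitary, $\iota_n$ is a unital normal $*$-functor that commutes with $\Phi$. Unitarity also gives
$$\sum_{s\gamma=v}\mu(v)\,\tau(\iota_n(x)_{\gamma\gamma})=\mu(v)^2\,\mathrm t(x)\qquad(x\in M^k_n).$$
Thus $\iota_n$ preserves $\mathrm t$, and the centre-valued trace of $\iota_n(x)$ is a scalar.

Let $M(k,l)$ be the inductive limit, completed with respect to $\mathrm t$. The functor $\Phi$ extends to it. Each $M^k=M(k,k)$ is hyperfinite with separable predual.

Each $M^k$ is also a factor. If $z$ is central, its expectations $z_n\in M_n^k$ are central and converge to $z$. Applying the centre-valued trace of $M^k_{n+1}$ shows that $z_{n+1}$ is within $\|z_{n+1}-z_n\|_2$ of a scalar. So $M^k\cong R$.

### 5.3 The Jones tower

By (2), $\cap(u_n\boxtimes u_n)\cup=\delta E(\bar u_n^*u_n)$. It follows that $\mathrm t(c_{k,n+1}^*\iota_n(c_{k,n}))=\delta^{k+1}\langle\bar u_n,u_n\rangle$, and hence
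$$\|\iota_n(c_{k,n})-c_{k,n+1}\|_2^2=\delta^{k+1}\|u_n-\bar u_n\|_2^2\le\delta^{k+1}4^{-n}.$$
So the bounded sequence $c_{k,n}$ converges in $\|\cdot\|_2$ to some $c_k\in M(k+2,k)$. The relations (15) pass to the limit.

Put $\mathcal E(y)=\delta^{-1}c_k^*\Phi(y)c_k$ for $y\in M^{k+1}$. By (15), $\Phi\circ\mathcal E$ is the trace-preserving expectation onto $\Phi(M^k)$. Also by (15), the projection $e=\delta^{-1}c_kc_k^*\in M^{k+2}$ satisfies
$$e\,\Phi(y)\,e=\Phi^2(\mathcal E(y))\,e,\qquad\mathcal E(e)=\delta^{-2},\qquad M^{k+2}e=\Phi(M^{k+1})e .$$
For the last identity, note that $zc_k=\Phi(y)c_k$ when $y=c_{k+1}^*\Phi(zc_k)$.

Hence $y\mapsto\delta\,\Phi(y)e$ is a unitary from $L^2(M^{k+1})$ onto $L^2(M^{k+2})e$, for the normalized traces. It identifies $e$ with the Jones projection onto $L^2(\Phi(M^k))$. The span of $\Phi(M^{k+1})\,e\,\Phi(M^{k+1})$ is a nonzero ideal in the II$_1$ factor $M^{k+2}$, so it is all of $M^{k+2}$.

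Therefore $M^0\subset M^1\subset M^2\subset\cdots$, with inclusions $\Phi$, is a Jones tower of index $\delta^2$.

### 5.4 The relative commutants

Let $y\in\Phi^k(M^0)'\cap M^k$ with $\|y\|\le1$. By (14), its expectation $y_n\in M^k_n$ lies in the $n$-th copy of $\mathcal P_k$. The expectation onto the $(n+1)$-st copy of $\mathcal P_k$ fixes $y_{n+1}$ and sends $\iota_n(y_n)$ to $\Theta_{u_n}(y_n)$. Hence
$$\|y_{n+1}-\Theta_{u_n}(y_n)\|_2\le\|y_{n+1}-\iota_n(y_n)\|_2\longrightarrow0 .$$

By Lemma 6, there is a bounded sequence $a_n$ in the finite-dimensional algebra $TL(k,k)$ such that the $(n+1)$-st copy of $a_n$ tends to $y$. Pass to a subsequence along which $a_n$ converges. By §5.3, the copies of the generators of $TL(k,k)$ converge to the Jones projections of the tower. So $y$ lies in the unital algebra generated by these projections.

For $k=1$ this says that $M^0\subset M^1$ is irreducible. For general $k$ it says that the standard invariant is TLJ. The values in $\mathbb E^2\cap[1,4]$ are covered by [J]. This proves Theorem A. ∎

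## 6. Proof of Theorem B

Take $q=|\nu|^{-1}$ and $N=M^0$. Let $X=L^2(M(1,0))$, with $N$ acting on the right by multiplication and on the left through $\Phi$.

The map $x\otimes y\mapsto\Phi(x)y$ is an isometry from $L^2(M(k,0))\otimes_NX$ into $L^2(M(k+1,0))$. It is onto, because $M(k,0)M(0,k)$ spans a nonzero ideal of $M^k$ and so its span contains 1. Thus $X^{\otimes k}=L^2(M(k,0))$, and
$$\operatorname{End}_{N\text{-}N}(X^{\otimes k})=\Phi^k(N)'\cap M^k$$
has dimension at most $\dim TL(k,k)$.

The bimodule $X$ is irreducible of dimension $\delta$. It is self-conjugate, because $c_0$ is a nonzero central vector in $X\otimes_NX$. By the universal property of $\operatorname{Rep}SU_\nu(2)$ [NT, §2.5], for one of the two signs $\nu=\pm q^{-1}$ there is a unitary tensor functor sending the fundamental representation to $X$.

This functor is faithful. By the dimension bound it sends irreducible objects to irreducible bimodules. These have distinct dimensions, so the functor is full.

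For the other sign, use Connes's automorphism of $R$ with outer period 2 and obstruction $-1$ [C]. It defines an invertible pseudoreal bimodule. Taking the external tensor product with it exchanges real and pseudoreal, and leaves the algebras $\operatorname{End}(X^{\otimes k})$ unchanged.

The passage to a minimal action is standard (see [Va, K]). A fully faithful unitary tensor functor from $\operatorname{Rep}G$ to the bimodules over $R$ gives a free action of the discrete dual $\hat G$ on $R\bar\otimes B(\ell^2)$. The dual action of $G$ on the crossed product is minimal. For $G=SU_\nu(2)$ the dual $\hat G$ is amenable [NT, §2.7], so the crossed product is an injective factor. Finally, tensor with the trivial action on the injective III$_1$ factor. ∎

For $\nu>0$, Vaes [Va] showed that a minimal action of $SU_\nu(2)$ on an injective factor forces $(\nu+\nu^{-1})^2\in\mathcal C(R)$. If Popa's conjecture holds, the range of $\nu\in(0,1)$ in Theorem B is therefore optimal.
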